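\documentclass[11pt,a4paper]{amsart}
\usepackage[a4paper,margin=3.2cm]{geometry}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[colorlinks=true]{hyperref}

\theoremstyle{definition}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{claim}[theorem]{Claim}
\numberwithin{equation}{section}

\newcommand{\QQ}{\mathbb{Q}}
\newcommand{\RR}{\mathbb{R}}
\newcommand{\CC}{\mathbb{C}}
\newcommand{\NN}{\mathbb{N}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\Gm}{\mathbb{G}_m}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\ov}{\overline}
\newcommand{\Qbar}{\ov{\QQ}}
\newcommand{\adeg}{\widehat{\deg}}
\newcommand{\slope}{\widehat{\mu}}
\newcommand{\mumax}{\widehat{\mu}_{\max}}
\newcommand{\mumin}{\widehat{\mu}_{\min}}
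\DeclareMathOperator{\height}{ht}
\DeclareMathOperator{\Sym}{Sym}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\cdiv}{div}
\DeclareMathOperator{\trdeg}{trdeg}
\DeclareMathOperator{\GVF}{GVF}

\title[Heights of cycles \& an absolute reverse Minkowski theorem]{Heights of cycles and a reverse Minkowski theorem over the algebraic numbers}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove a reverse Minkowski theorem over $\Qbar$. In a Hermitian bundle without subbundles of positive degree, the vectors of multiplicative height at most $r$ lie on an algebraic set of dimension at most $14r^2$, whatever the rank and the field of definition. This follows from a lower bound for the heights of all cycles. In the opposite direction, in a semistable bundle of rank $n$ and degree zero the vectors of height at most $1.34\sqrt n$ are Zariski dense. Both bounds are optimal up to a constant factor.

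As an application, we bound the heights of generic complete intersections in an arbitrary projective variety, with no loss depending on the dimensions of the linear systems.
\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

A subvariety of $\PP^{n-1}$ of large dimension cannot have small height. Faltings \cite{Fal} showed that its Fubini--Study height is non-negative, and Bost, Gillet and Soul\'e \cite[Theorem 5.2.3]{BGS} found the exact bound: if the affine cone $X$ over the subvariety has dimension $d$, then
\begin{equation}\label{eq:BGS}
 \frac{\height(X)}{\deg X}\ \geq\ \frac d2\Big(\frac12+\dots+\frac1d\Big)=\frac d2\log d+O(d).
\end{equation}
Equality holds for coordinate subspaces, in which the vectors of roots of unity form a Zariski dense set of multiplicative height $\sqrt d$. The same supply of generic small points underlies the work of Destic, Hultberg and Szachniewicz \cite{DHS}. They twist the coefficients of Laurent polynomials by such points and compute the limit height of the resulting complete intersections, which proves a conjecture of Gualdi.

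These results use an integral orthonormal basis, and the torus that comes with it. Most Hermitian bundles of Diophantine geometry have no such basis: think of the sections of a line bundle on a non-toric variety, or the solutions of a linear system. Usually only their Harder--Narasimhan slopes are accessible. The purpose of this article is to show that the slopes suffice. Up to absolute constants, small points are never more abundant, and generic points never more expensive, than in the toric case.

Our first result extends \eqref{eq:BGS} to all Hermitian bundles. The notation is recalled in Section~\ref{sec:preliminaries}.

\begin{theorem}[Theorem~\ref{thm:cycles}]\label{thm:intro_cycles}
Let $E$ be a Hermitian bundle over a number field and let $X\subset E\otimes\Qbar$ be a cone of dimension $d$. Then
\[
 \frac{\height(X)}{\deg X}\ \geq\ \frac12\log\frac{d!}{5^d}-d\,\mumax(E).
\]
\end{theorem}

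Without the first term on the right, this is a formal consequence of Zhang's inequalities \cite{Zha95a}. The content of the theorem is the term $\frac d2\log d+O(d)$. It has the following meaning for the multiplicative height $H$ of vectors.

\begin{theorem}[Corollary~\ref{cor:reverse}]\label{thm:intro_reverse}
Let $E$ be a Hermitian bundle over a number field with $\mumax(E)\leq0$. For every $r>0$, the Zariski closure of $\{x\in E\otimes\Qbar : x\neq 0,\ H(x)\leq r\}$ has dimension at most $14r^2$.
\end{theorem}

For the trivial bundle of rank $n\geq r^2\geq 1$ the dimension is at least $\lfloor r^2\rfloor$. The statement should be compared with the reverse Minkowski theorem, conjectured by Dadush and proved by Regev and Stephens-Davidowitz \cite{RSD}: a Euclidean lattice of rank $n\geq 2$ with $\mumax\leq0$ has at most $2\exp(Cr^2\log^2n)$ points of norm at most $r$. Over $\Qbar$ the dimension replaces the logarithm of the number of points. Our bound involves neither the rank nor a discriminant.

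It can also be phrased in terms of globally valued fields. The height extends continuously to the GVF analytification $\PP(E)_{\GVF}$ by \cite[Section 3]{DHS}. By \cite[Theorem A]{Sza}, each point of this space is a limit of algebraic points that are generic in the subvariety which it defines. So if $\mumax(E)\leq 0$, every point $x$ of $\PP(E)$ with values in a GVF extension of $\Qbar$ satisfies
\[
 1+\trdeg\Qbar(x)\leq14\,H(x)^2.
\]

The proofs rest on a bound in the opposite direction. Let $Z(E)$ be the infimum of those $r$ for which the vectors of height at most $r$ are Zariski dense in $E\otimes\Qbar$, so that $\log Z(E)$ is the essential minimum of $\PP(E)$. We write $\gamma$ for Euler's constant.

\begin{theorem}[Theorem~\ref{thm:minimum}]\label{thm:intro_minimum}
Let $E$ be a Hermitian bundle over a number field, with Harder--Narasimhan slopes $\mu_1\geq\dots\geq\mu_n$. Then
\[
 Z(E)^2\leq e^\gamma\sum_{i=1}^ne^{-2\mu_i}.
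\]
If $E$ is semistable of degree zero, then $e^{\gamma-1}n\leq Z(E)^2\leq e^\gamma n$.
\end{theorem}

For an orthogonal sum of line bundles one has $Z(E)^2=\sum e^{-2\mu_i}$, so only the factor $e^\gamma=1.78\ldots$ is in question. The absolute Siegel lemma of Roy and Thunder \cite{RT} and of Zhang \cite{Zha95a} gives one vector of height $O(\sqrt n)$ in a bundle of degree zero. Theorem~\ref{thm:intro_minimum} says that, in the semistable case, a generic vector costs no more. The best earlier bound for $Z(E)$ that we know is linear in $n$ and is due to Balla\"y \cite{Bal}, following work of Gaudron and R\'emond \cite{GR13,GR17}.

Such generic vectors can play the part of roots of unity in an arbitrary linear system. This gives a counterpart of \cite[Theorem 1.1]{DHS} for all projective varieties. It is an inequality, with Fubini--Study metrics in the place of Ronkin metrics.

\begin{theorem}[Theorem~\ref{thm:intersections}]\label{thm:intro_intersections}
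Let $Y$ be a projective variety of dimension $N$ over $\Qbar$. For $j=1,\dots,m$, where $m\leq N$, let $E_j$ be a Hermitian bundle, let $\varphi_j:Y\to\PP(E_j)$ be a morphism and let $c_j>\mumax(E_j)+\gamma/2$. Denote by $\ov L_j$ the bundle $\varphi_j^*\ov{\cO(1)}$ with its Archimedean metrics multiplied by $e^{-c_j}$. Let $\ov D_0,\dots,\ov D_{N-m}$ be semipositive adelic line bundles on $Y$. Then, for a Zariski dense set of $(\ell_1,\dots,\ell_m)\in\prod E_j^\vee$, the divisors $V_j=\cdiv(\varphi_j^*\ell_j)$ intersect properly and
\[
 \adeg(\ov D_0,\dots,\ov D_{N-m}\mid V_1\cdots V_m)\leq\adeg(\ov D_0,\dots,\ov D_{N-m},\ov L_1,\dots,\ov L_m\mid Y).
\]
\end{theorem}

Our method is algebro-geometric and does not use \cite{RSD}. The main new step is Proposition~\ref{prop:tangent}. It allows one to divide $E$ by a \emph{non-linear} cone of small points, by passing to the quotient of $E$ by a tangent space of the cone. For linear cones this is modelled on the induction by projections that Kannan and Lov\'asz \cite{KL} use for covering radii. The differentiation of a polynomial along a subvariety of constant multiplicity is familiar from zero estimates and the product theorem \cite{Fal}. To obtain Theorem~\ref{thm:intro_cycles} we degenerate a cycle until it is Chow semistable, and then nearly fill a bundle with its tangent spaces. The degeneration uses optimal filtrations in the manner of Kempf \cite{Kem} and Ramanan and Ramanathan \cite{RR}, a technique applied to Hermitian bundles by Chen \cite{Che} and by Bost and Chen \cite{BC}. The relation between Chow semistability and lower bounds for heights goes back to Bost \cite{Bos} and Zhang \cite{Zha96}. We do not determine the best constants in the theorems above.

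Section~\ref{sec:preliminaries} fixes notation and states the results that we quote. Section~\ref{sec:minima} is devoted to Theorem~\ref{thm:intro_minimum}. We deduce Theorems~\ref{thm:intro_cycles} and~\ref{thm:intro_reverse} in Section~\ref{sec:cycles}, and Theorem~\ref{thm:intro_intersections} in Section~\ref{sec:intersections}.

\section{Preliminaries}\label{sec:preliminaries}

All varieties and linear spaces are over $\Qbar$. In each argument, $K$ is a number field over which the objects at hand are defined, and we enlarge it when necessary. For a place $v$ of $K$ we put $n_v=[K_v:\QQ_v]/[K:\QQ]$, and $|\cdot|_v$ is the absolute value on $\CC_v$ extending the standard one on $\QQ_v$. In particular $\sum_{v\mid\infty}n_v=1$. We write $\eta_n=1+\frac12+\dots+\frac1n$ and recall that
\begin{equation}\label{eq:harmonic}
 \log n+\gamma\leq\eta_n\leq\log n+\gamma+\tfrac1{2n},\qquad \log n!\geq n\log n-n+1.
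\end{equation}

\subsection{Hermitian bundles}

A \emph{Hermitian bundle} is a finitely generated projective $\cO_K$-module together with Hermitian norms at the Archimedean places, invariant under complex conjugation. We identify it with its base changes, and denote both the bundle and the underlying $\Qbar$-vector space by $E$. Each $\CC_v$-vector space $E_v$ carries a norm $\|\cdot\|_v$, which at a finite place is defined by the module. Subspaces, quotients, duals and orthogonal sums of Hermitian bundles are Hermitian bundles. At every place, a filtration of $E$ admits a splitting that identifies $E_v$ isometrically with the orthogonal sum of the graded pieces.

The \emph{height} of a non-zero vector is $H(x)=\prod_v\|x\|_v^{n_v}$. If $x_1,\dots,x_n$ is a basis, then $\adeg E=-\log H(x_1\wedge\dots\wedge x_n)$ and $\slope(E)=\adeg E/n$. We denote by $\mumax(E)$ the largest slope of a non-zero subspace and by $\mumin(E)=-\mumax(E^\vee)$ the smallest slope of a non-zero quotient. The bundle is \emph{semistable} if these agree. An orthogonal sum of semistable bundles of the same slope is semistable. Every $E$ has a Harder--Narasimhan filtration, whose graded pieces are semistable of strictly decreasing slopes. These slopes, repeated according to rank, are $\mu_1\geq\dots\geq\mu_n$. See \cite{BC,GR13} for this material.

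For $t\in\RR$, let $E(t)$ be $E$ with its Archimedean norms multiplied by $e^{-t}$. This adds $t$ to all slopes and multiplies all heights by $e^{-t}$.

\subsection{Cones and their minima}

By a \emph{cone} we mean an irreducible closed subvariety $X\subset E$ of dimension $d\geq1$ that is stable under scalars. It defines a subvariety $\PP(X)$ of the space $\PP(E)$ of lines in $E$. The inclusion $\cO(-1)\subset E\otimes\cO$ defines a semipositive adelic line bundle $\ov{\cO(1)}$ on $\PP(E)$. We put
\[
 \deg X=\deg\PP(X),\qquad\height(X)=\adeg\big(\ov{\cO(1)}^{\,d}\mid\PP(X)\big),
\]
where arithmetic intersection numbers are normalized to be independent of $K$. An \emph{effective $d$-cycle} is a formal sum of $d$-dimensional cones, and we extend $\deg$ and $\height$ additively. By \cite[Section 4.1]{BGS}, a linear subspace $W$ of dimension $d$ has
\begin{equation}\label{eq:linear}
 \height(W)=\tfrac d2(\eta_d-1)-\adeg W.
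\end{equation}

\begin{definition}
For a cone $X$, let $Z(X)$ be the infimum of those $r$ for which $\{x\in X\setminus\{0\}:H(x)\leq r\}$ is Zariski dense in $X$. We put $Z(0)=0$. For $1\leq d\leq\dim E$, the \emph{$d$-th Zhang minimum} $Z_d(E)$ is the infimum of $Z(X)$ over the cones $X\subset E$ of dimension at least $d$.
\end{definition}

\begin{theorem}[{\cite[Theorem 5.2]{Zha95a}, \cite[Theorem 1.10]{Zha95b}}]\label{thm:zhang}
Every cone $X$ of dimension $d$ satisfies $\height(X)\leq d\deg X\cdot\log Z(X)$. Moreover, if $E$ has rank $n$, then $\sum_{d=1}^n\log Z_d(E)\leq\height(E)$.
\end{theorem}

In view of \eqref{eq:linear}, this gives
\begin{equation}\label{eq:zhang}
 \prod_{d=1}^nZ_d(E)^2\ \leq\ e^{n(\eta_n-1)-2\adeg E}\ \leq\ Z(E)^{2n}.
\end{equation}
We also need the fact that the essential minimum is witnessed by small sections.

\begin{theorem}[{\cite[Theorems 1.1 and 1.2]{Bal}}]\label{thm:ballay}
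Let $Y$ be a normal projective variety and let $\ov L$ be a semipositive adelic line bundle on $Y$ with $L$ ample. For every real $t$ smaller than the essential minimum of $\ov L$, there are an integer $k\geq1$ and a non-zero $s\in H^0(Y,L^{\otimes k})$ with $\sum_vn_v\log\sup\|s\|_v\leq-kt$.
\end{theorem}

For a non-zero homogeneous polynomial $P$ on $E$, let $\|P\|_v$ be the supremum of $|P|_v$ on the unit ball of $E_v$ and let $h(P)=\sum_vn_v\log\|P\|_v$.

\begin{corollary}\label{cor:duality}
If $E\neq0$, then $\log Z(E)$ is the supremum of $-h(P)/\deg P$ over the non-zero homogeneous polynomials $P$ of positive degree.
\end{corollary}

\begin{proof}
If $P(x)\neq0$, the product formula gives $0\leq h(P)+\deg P\cdot\log H(x)$. Hence $\log Z(E)$ is at least the supremum. The converse is Theorem~\ref{thm:ballay} for $Y=\PP(E)$.
\end{proof}

Finally, we recall the induction formula for heights \cite{BGS,CLT}. Let $\ov L,\ov M_1,\dots,\ov M_p$ be semipositive adelic line bundles on a projective variety, let $Y'$ be an effective cycle of dimension $p$ on it, and let $s$ be a section of $L$ that vanishes on no component of $Y'$. Then
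\begin{equation}\label{eq:induction}
\begin{split}
 \adeg(\ov M_1,\dots,\ov M_p\mid Y'\cdot\cdiv s)={}&\adeg(\ov L,\ov M_1,\dots,\ov M_p\mid Y')\\
 &+\sum_vn_v\int\log\|s\|_v\,d\omega_v,
\end{split}
\end{equation}
where $\omega_v$ is a positive measure of mass $M_1\cdots M_p\cdot Y'$ which does not depend on $s$.

\subsection{Heights of resultants}

Let $X$ be an effective $d$-cycle of degree $\delta$ in $E$. Its \emph{resultant}, or Chow form, is a non-zero element $R_X\in(\Sym^\delta E)^{\otimes d}$ defined up to a scalar. As a polynomial on $(E^\vee)^d$, it vanishes at $(\ell_1,\dots,\ell_d)$ exactly when the $\ell_j$ have a common zero other than $0$ on the support $|X|$. It determines $X$, and its formation commutes with the action of $\mathrm{GL}(E)$.

For a finite place $v$, let $m_v(R_X)$ be the logarithm of the largest absolute value of a coefficient of $R_X$ in an orthonormal basis of $E_v$. For an Archimedean place, let $m_v(R_X)$ be the expectation of $\log|R_X(\ell_1,\dots,\ell_d)|_v$, where the $\ell_j$ are independent standard complex Gaussian vectors of $E_v^\vee$. Then
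\begin{equation}\label{eq:resultant}
 \height(X)=\sum_vn_v\,m_v(R_X)+\frac\gamma2\,d\delta .
\end{equation}
This is the formula of \cite[Section 4.3]{BGS}, also used in \cite[Section 3.2]{DHS}. There the average is taken over unit spheres and the constant is $\frac12d\delta\,\eta_{n-1}$, with $n=\dim E$. The two versions agree because $\log\|\ell_j\|^2$ has expectation $\eta_{n-1}-\gamma$.

\begin{remark}\label{rem:limit}
Let $\lambda:\Gm\to\mathrm{GL}(E)$ be a one-parameter subgroup and write $\lambda(z)R_X=\sum_iz^iR_i$. Since Chow varieties are projective, the first non-zero $R_i$ is the resultant of an effective $d$-cycle $X_0=\lim_{z\to0}\lambda(z)X$ of degree $\delta$. Its support lies in the closure of $\bigcup_z\lambda(z)|X|$.
\end{remark}

\section{Essential minima}\label{sec:minima}

The aim of this section is the following bound.

\begin{theorem}\label{thm:minimum}
Let $E$ be a Hermitian bundle with Harder--Narasimhan slopes $\mu_1\geq\dots\geq\mu_n$. Then $Z(E)^2\leq e^\gamma\sum_{i}e^{-2\mu_i}$. If $E$ is semistable of degree zero, then $e^{\gamma-1}n\leq Z(E)^2\leq e^\gamma n$.
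\end{theorem}

\subsection{Dividing by a cone}

\begin{proposition}\label{prop:tangent}
Let $X\subset E$ be a cone. Then
\[
 Z(E)^2\leq Z(X)^2+\sup_TZ(E/T)^2,
\]
where $T\subset E$ runs over the tangent spaces of $X$ at its smooth points.
\end{proposition}

\begin{proof}
We may assume that the supremum is finite. Fix $r>Z(X)$ and $s>\sup_TZ(E/T)$, and put $\theta=s^2/(r^2+s^2)$. Let $P$ be a non-zero homogeneous polynomial of degree $k\geq1$ on $E$. By Corollary~\ref{cor:duality}, it is enough to show that $-h(P)\leq\frac k2\log(r^2+s^2)$.

Let $j\leq k$ be the smallest order of vanishing of $P$ at a point of $X$. It is attained on a dense open subset of $X$. So there is a smooth point $w\neq0$ of $X$ with $H(w)\leq r$ at which $P$ has order exactly $j$. If $j=0$, the product formula gives $-h(P)\leq k\log r$ and we are done. Assume $j\geq1$. Let $T$ be the tangent space of $X$ at $w$, and let $P_j\neq0$ be the term of degree $j$ of the polynomial $u\mapsto P(w+u)$.

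We first check that $P_j$ is invariant under translation by $T$. For every multi-index $\alpha$ of length $j-1$, the polynomial $\partial^\alpha P$ vanishes on $X$. Its differential at $w$ is the linear form $\partial^\alpha P_j$, which therefore vanishes on $T$. So for $t\in T$, all derivatives of order $j-1$ of the form $\partial_tP_j$ vanish. This form has degree $j-1$, hence it is zero. Thus $P_j$ comes from a non-zero form $P'$ of degree $j$ on $E/T$.

Next we estimate $P'$ at each place $v$. Rescale $w$ to a unit vector $w_v\in E_v$. A unit vector of $(E/T)_v$ lifts to a unit vector $u\in E_v$. By homogeneity, the coefficient of $a^{k-j}b^j$ in the binary form $P(aw_v+bu)$ has absolute value $|P_j(u)|_v\|w\|_v^{j-k}$. If $v$ is finite, this binary form is bounded by $\|P\|_v$ on the unit bidisc, and so are its coefficients. Hence
\[
 \|P'\|_v\leq\|P\|_v\|w\|_v^{k-j}.
\]
If $v$ is Archimedean, then $u$ is orthogonal to $T_v$. As $X$ is a cone we have $w\in T$, so $aw_v+bu$ is a unit vector whenever $|a|^2=1-\theta$ and $|b|^2=\theta$. Cauchy's inequality gives
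\[
 \|P'\|_v\leq\|P\|_v\|w\|_v^{k-j}(1-\theta)^{-(k-j)/2}\theta^{-j/2}.
\]

We sum the logarithms of these estimates with the weights $n_v$. Corollary~\ref{cor:duality} for $E/T$ gives $h(P')\geq-j\log s$, and so
\[
 -h(P)\leq(k-j)\log\frac r{\sqrt{1-\theta}}+j\log\frac s{\sqrt\theta}=\frac k2\log(r^2+s^2).\qedhere
\]
\end{proof}

We have no control over the height of $T$ or its field of definition. None is needed, because the condition $\mumin\geq0$ passes to every quotient over $\Qbar$.

\begin{proof}[Proof of Theorem~\ref{thm:minimum}]
We first show, by induction on the rank $n\geq 0$, that
\begin{equation}\label{eq:nef_case}
 Z(E)^2\leq e^\gamma n\qquad\text{if all quotients of $E$ have non-negative degree.}
\end{equation}
Let $n\geq1$. By \eqref{eq:zhang} and \eqref{eq:harmonic},
\[
 \prod_{d=1}^nZ_d(E)^2\leq e^{n(\eta_n-1)}<e^{\gamma n}n!=\prod_{d=1}^ne^\gamma d.
\]
Hence $Z_d(E)^2<e^\gamma d$ for some $d$, and so there is a cone $X$ with $Z(X)^2<e^\gamma\dim X$. By induction, $Z(E/T)^2\leq e^\gamma(n-\dim X)$ for every subspace $T$ of dimension $\dim X$. Now Proposition~\ref{prop:tangent} gives \eqref{eq:nef_case}.

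After twisting, \eqref{eq:nef_case} shows that a semistable bundle $G$ satisfies $Z(G)^2\leq e^\gamma\dim G\cdot e^{-2\slope(G)}$. For a linear subspace $W$, Proposition~\ref{prop:tangent} reads $Z(E)^2\leq Z(W)^2+Z(E/W)^2$. Applying this along the Harder--Narasimhan filtration yields the first assertion. The lower bound in the second follows from \eqref{eq:zhang} and \eqref{eq:harmonic}.
\end{proof}

\begin{remark}
Let $E$ be $\mathbb Z^n$ with the Archimedean norm $\|x\|^2=\sum a_i|x_i|^2$, and put $A=\sum a_i=\sum e^{-2\mu_i}$. Vectors of roots of unity have height $\sqrt A$. Conversely, $\|x\|^2\geq A\prod|x_i|^{2a_i/A}$, and $\max|x_i|_v\geq\prod|x_i|_v^{a_i/A}$ at finite places. So $H(x)\geq\sqrt A$ whenever no coordinate of $x$ vanishes. Thus $Z(E)^2=A$, and the constant $e^\gamma$ cannot be replaced by a number smaller than $1$.
\end{remark}

\subsection{Changing the Archimedean norms}

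On average over its conjugates, a generic vector of roots of unity has size $1$ in every direction. The next statement is the substitute for this property.

\begin{proposition}\label{prop:trace}
Let $E\neq 0$ be a Hermitian bundle. Let $E^q$ be the Hermitian bundle with the same module and with Archimedean norms $\sqrt{q_v}$, for positive definite Hermitian forms $q_v$. Then
\[
 Z(E^q)^2\leq e^{\gamma-2\mumin(E)}\sum_{v\mid\infty}n_v\tr q_v,
\]
where the traces are taken with respect to the norms of $E$.
\end{proposition}

\begin{proof}
Twisting $E$ changes neither side, so we may assume $\mumin(E)=0$. Let $0=W_0\subset\dots\subset W_p=E$ be the Harder--Narasimhan filtration of $E^q$. Let $G_b=W_b/W_{b-1}$ have rank $r_b$, slope $\lambda_b$ for the norms induced by $E$, and slope $\nu_b$ for those induced by $E^q$. Denote by $q_{b,v}$ the form that $q_v$ induces on $G_{b,v}$.

Identify $G_{b,v}$ with the orthogonal complement of $W_{b-1,v}$ in $W_{b,v}$ for the norm of $E$. Then $q_{b,v}$ is at most the restriction of $q_v$, so $\sum_b\tr q_{b,v}\leq\tr q_v$. On the other hand, $\sum_{v\mid\infty}n_v\log\det q_{b,v}=2r_b(\lambda_b-\nu_b)$. The inequality of arithmetic and geometric means gives
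\[
 \sum_{v\mid\infty}n_v\tr q_v\geq\sum_br_be^{2\lambda_b-2\nu_b}\geq\sum_br_be^{-2\nu_b}+2\sum_be^{-2\nu_b}r_b\lambda_b.
\]
The last sum is non-negative by partial summation. Indeed, the numbers $e^{-2\nu_b}$ are positive and increasing, while $\sum_{b\geq a}r_b\lambda_b=\adeg(E/W_{a-1})\geq0$ for every $a$. It remains to apply Theorem~\ref{thm:minimum} to $E^q$.
\end{proof}

\section{Heights of cycles}\label{sec:cycles}

We now turn the upper bound of Section~\ref{sec:minima} into a lower bound.

\begin{theorem}\label{thm:cycles}
Every effective $d$-cycle $X$ in a Hermitian bundle $E$ satisfies
\[
 \height(X)\geq\Big(\frac12\log\frac{d!}{5^d}-d\,\mumax(E)\Big)\deg X.
\]
\end{theorem}

\begin{corollary}\label{cor:reverse}
Every cone $X\subset E$ satisfies $\dim X\leq14\,e^{2\mumax(E)}Z(X)^2$. In particular, the Zariski closure of $\{x\in E\setminus\{0\}:H(x)\leq r\}$ has dimension at most $14\,e^{2\mumax(E)}r^2$.
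\end{corollary}

\begin{proof}
Let $d=\dim X$. Theorems~\ref{thm:zhang} and~\ref{thm:cycles} give
\[
 e^{2\mumax(E)}Z(X)^2\geq\frac{(d!)^{1/d}}5\geq\frac d{5e}\geq\frac d{14}.
\]
Each irreducible component $X$ of the closure is a cone with $Z(X)\leq r$.
\end{proof}

Throughout this section we consider orthogonal sums $E=E_1\oplus\dots\oplus E_p$ of non-zero Hermitian bundles. A cone is called \emph{graded} if it is stable under the torus $\Gm^p$ that scales the summands. The resultant of a graded cone of dimension $d$ and degree $\delta$ is an eigenvector of this torus. So it is homogeneous of some degree $a_i\geq0$ in each $E_i$, and $\sum a_i=d\delta$.

\subsection{Degenerations}

Suppose that each $E_i$ carries a filtration by subspaces, and let $(G_b)_{b\in B}$ be the family of all the non-zero graded pieces. Call $c\in\RR^B$ \emph{decreasing} if, within each $E_i$, the numbers $c_b$ strictly decrease as one goes up the filtration. Splitting the filtrations identifies the vector spaces $E$ and $G=\bigoplus G_b$. Every monomial of a resultant then has a multidegree $\alpha\in\NN^B$ and a weight $\langle c,\alpha\rangle$. If $c$ is decreasing, a change of splitting alters a monomial only by monomials of larger weight. Hence the least weight occurring in a resultant, and the part of that weight, do not depend on the splitting.

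\begin{lemma}\label{lem:degeneration}
Let $X$ be an effective $d$-cycle in $E$ and let $c$ be decreasing. There exist a multidegree $\alpha$ of least weight among those occurring in $R_X$, and an effective $d$-cycle $X_0$ in the orthogonal sum $\bigoplus_bG_b(-\slope(G_b))$, such that the components of $X_0$ are graded, $\deg X_0=\deg X$, and
\[
 \height(X_0)\leq\height(X)+\sum_b\alpha_b\,\slope(G_b).
\]
\end{lemma}

\begin{proof}
A small perturbation of $c$ is still decreasing and creates no new multidegrees of least weight. So we may assume that there is only one such multidegree $\alpha$, that $c$ is rational, and after scaling that $c$ is integral. Let $\lambda(z)$ act on $G_b$ by $z^{c_b}$. By Remark~\ref{rem:limit}, the part $R_0$ of $R_X$ of multidegree $\alpha$ is the resultant of a cycle $X_0$ in $G$ of the same degree. This cycle is invariant under $\Gm^B$. As this group is connected, the components are graded.

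We claim that $m_v(R_0)\leq m_v(R_X)$ at every place, where $G$ is the orthogonal sum of the $G_b$. We may compute with an isometric splitting of $E_v$. If $v$ is finite, the coefficients of $R_0$ are among those of $R_X$. If $v$ is Archimedean, $\lambda(z)$ is unitary for $|z|=1$, so $m_v(R_X)$ is the average of $m_v(z^{-\langle c,\alpha\rangle}\lambda(z)R_X)$ over the unit circle. The expression $z^{-\langle c,\alpha\rangle}\lambda(z)R_X$ is a polynomial in $z$ with constant term $R_0$, and the claim follows from Jensen's formula.

By \eqref{eq:resultant}, the height of $X_0$ in $G$ is at most $\height(X)$. Multiplying the Archimedean norms of $G_b$ by $e^{\slope(G_b)}$ multiplies the standard Gaussian vector of the dual of $G_{b}$ by the same factor. This adds $\alpha_b\slope(G_b)$ to each Archimedean $m_v(R_0)$.
\end{proof}

The next lemma is purely geometric.

\begin{lemma}\label{lem:projection}
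Let $X$ be a cone of dimension $d$ and degree $\delta$ in a vector space $W\oplus Q$, and let $f$ be the dimension of its projection to $Q$. Then every monomial of $R_X$ has degree at most $\delta f$ in $Q$.
\end{lemma}

\begin{proof}
Let $Y\subset Q$ be the closure of the projection, and let $\lambda(z)$ act by $z$ on $W$ and trivially on $Q$. By Remark~\ref{rem:limit}, the part $R_0$ of $R_X$ of highest degree in $Q$ is the resultant of a cycle $X_0$ supported in $W\times Y$. In particular $\dim(|X_0|\cap Q)\leq f$.

General linear forms $\ell_1,\dots,\ell_f$ therefore cut $|X_0|$ in a set $X'$ of dimension $d-f$ with $X'\cap Q=\{0\}$. The linear forms vanishing on $Q$ have no common zero on $X'\setminus\{0\}$, so $d-f$ general ones $\ell_{f+1},\dots,\ell_d$ have none either. Thus $R_0(\ell_1,\dots,\ell_d)\neq0$. It follows that $R_0$ has a monomial whose last $d-f$ tensor factors lie in $\Sym^\delta W$. Its degree in $Q$ is at most $\delta f$.
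\end{proof}

\subsection{Semistable cones}

A \emph{weighting} of $E=\bigoplus E_i$ consists of a basis of each $E_i$ and of a real number for each basis vector, such that the numbers belonging to each $E_i$ sum to zero. We write these numbers as a vector $c\in\RR^n$, where $n=\dim E$. The weight of a monomial is the sum of the numbers attached to its factors. For a cone $X$, let $\nu_X(c)$ be the least weight of a monomial of $R_X$. As above, it depends only on the weighted filtrations of the $E_i$ that the weighting defines.

\begin{definition}
A graded cone $X$ is \emph{semistable} if $\nu_X(c)\leq0$ for all weightings.
\end{definition}

This is the Hilbert--Mumford criterion for the action of $\prod\mathrm{SL}(E_i)$ on $R_X$.

\begin{proposition}\label{prop:semistable}
Suppose that each $E_i$ is semistable of degree zero, and let $X\subset E$ be a semistable graded cone of dimension $d$. Then $Z(X)^2\geq d/5$.
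\end{proposition}

\begin{proof}
Let $\delta=\deg X$, let $r_i=\dim E_i$, and let $a_i$ be the degree of $R_X$ in $E_i$. Choose an integer $M\geq1$ such that all the numbers $m_i=Ma_i/(\delta r_i)$ are integers.

Consider subspaces $W_i\subset E_i$ with complements $Q_i$, and put $\rho_i=\dim Q_i/r_i$. Giving the weight $\rho_i$ to $W_i$ and $\rho_i-1$ to $Q_i$ defines a weighting. The weight of a monomial of $R_X$ is $\sum a_i\rho_i$ minus its degree in $\bigoplus Q_i$. Some monomial has non-positive weight, so Lemma~\ref{lem:projection} gives
\begin{equation}\label{eq:spread}
 \dim\Big(\text{image of $X$ in }\bigoplus_iE_i/W_i\Big)\geq\frac1\delta\sum_ia_i\rho_i=\frac1M\sum_im_i\dim(E_i/W_i).
\end{equation}

Put $E'=\bigoplus_iE_i^{\oplus m_i}$. This bundle is semistable of degree zero and rank $Md$. Let $I=\{i:m_i>0\}$. For $\mathbf j=(j_i)\in\prod_{i\in I}\{1,\dots,m_i\}$, let $\iota_{\mathbf j}:E\to E'$ send $E_i$ to its $j_i$-th copy if $i\in I$, and to zero otherwise.

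\begin{claim}
Every non-zero quotient $Q=E'/W$ contains a cone $Y$ with $\dim Y\geq\dim Q/M$ and $Z(Y)\leq Z(X)$.
\end{claim}

\begin{proof}
Let $f_{\mathbf j}(W)$ be the dimension of the image of $\iota_{\mathbf j}(X)$ in $E'/W$. It is the largest rank of a map $T\to E'/W$, where $T$ is the tangent space at a smooth point of $X$. So $f_{\mathbf j}$ is lower semicontinuous on the Grassmannian. Since $X$ is graded, $f_{\mathbf j}$ is invariant under the torus that scales the $\sum m_i$ summands of $E'$. The closure of the orbit of $W$ contains a fixed point of this torus, which has the form $W'=\bigoplus_{i,j}W_{ij}$ with $W_{ij}$ inside the $j$-th copy of $E_i$. By \eqref{eq:spread}, with $W_i=E_i$ for $i\notin I$,
\[
 f_{\mathbf j}(W)\geq f_{\mathbf j}(W')\geq\frac1M\sum_{i\in I}m_i\dim(E_i/W_{ij_i}).
\]
The average of the right hand side over $\mathbf j$ is $\frac1M\dim(E'/W')=\frac1M\dim Q$. So for some $\mathbf j$, the closure $Y$ of the image of $X$ in $Q$ has dimension at least $\dim Q/M>0$. The map $E\to Q$ does not increase norms at any place, whence $Z(Y)\leq Z(X)$.
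\end{proof}

For real $t\geq0$, let $z(t)$ be the supremum of $Z(Q)^2$ over the quotients $Q$ of $E'$ of rank at most $t$. By the claim and Proposition~\ref{prop:tangent},
\[
 z(t)\leq Z(X)^2+z\big((1-\tfrac1M)t\big).
\]
We apply this $2M$ times, starting from $t=Md$, and use $(1-\frac1M)^{2M}\leq e^{-2}$. We have $z(t)\leq e^\gamma t$ by \eqref{eq:nef_case}, and Theorem~\ref{thm:minimum} bounds $Z(E')$ from below. Hence
\[
 e^{\gamma-1}Md\leq Z(E')^2\leq2M\,Z(X)^2+e^{\gamma-2}Md.
\]
It remains to note that $\frac12e^\gamma(e^{-1}-e^{-2})=0.207\ldots>\frac15$.
\end{proof}

\subsection{Reduction to the semistable case}

\begin{lemma}\label{lem:unstable}
Suppose that each of $E_1,\dots,E_p$ is semistable of degree zero, and let $X\subset E$ be a graded cone of dimension $d$ that is not semistable. Then there is an orthogonal sum $G$ of more than $p$ non-zero semistable bundles of degree zero, with $\dim G=\dim E$, and an effective $d$-cycle $X_0$ in $G$ with graded components, such that $\deg X_0=\deg X$ and $\height(X_0)\leq\height(X)$.
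\end{lemma}

\begin{proof}
As the bases vary, only finitely many sets of monomials can occur in $R_X$. So $\nu_X$ attains a maximum $\beta>0$ on the weightings of Euclidean norm $1$. Let $c$ be a weighting that attains it. It defines a filtration of each $E_i$, with decreasing weights on the graded pieces. Refine these filtrations by the Harder--Narasimhan filtrations of their graded pieces. The new graded pieces $G_b$ are semistable. There are more than $p$ of them, because $c\neq0$ and $c$ sums to zero on each $E_i$. We pass to bases adapted to the refined filtrations, which does not change $\nu_X(c)$.

Let $\mu\in\RR^n$ assign the number $\slope(G_b)$ to the basis vectors belonging to $G_b$. It is a weighting since $\adeg E_i=0$. Moreover $\langle c,\mu\rangle\leq0$. Indeed, let $W_1\subset\dots\subset W_l=E_i$ be the unrefined filtration of $E_i$, with weights $c_1>\dots>c_l$. Then the contribution of $E_i$ to $\langle c,\mu\rangle$ is $\sum_{a<l}(c_a-c_{a+1})\adeg W_a$, and $\adeg W_a\leq0$.

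Let $\beta'$ be the least $\mu$-weight among the monomials of $R_X$ of $c$-weight $\beta$. For all small $\varepsilon>0$, the maximality of $\beta$ gives
\[
 \beta+\varepsilon\beta'=\nu_X(c+\varepsilon\mu)\leq\beta\|c+\varepsilon\mu\|\leq\beta\sqrt{1+\varepsilon^2\|\mu\|^2}.
\]
Therefore $\beta'\leq0$. Fix a small $\varepsilon>0$. Then $c+\varepsilon\mu$ is constant on each $G_b$ and decreasing for the refined filtrations. Every multidegree $\alpha$ of least $(c+\varepsilon\mu)$-weight in $R_X$ satisfies $\sum_b\alpha_b\slope(G_b)=\beta'\leq0$. We conclude by Lemma~\ref{lem:degeneration}.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:cycles}]
Replacing $E$ by $E(t)$ subtracts $td\deg X$ from both sides, so we may assume $\mumax(E)=0$. Put $\kappa_d=\frac12\log(d!/5^d)$. We prove by induction on $d$ that $\height(X)\geq \kappa_d\deg X$ for all effective $d$-cycles in all bundles with $\mumax\leq0$. For $d=1$, a cone $X$ is a line and $\height(X)=-\adeg X\geq0>\kappa_1$.

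Let $d\geq2$ and suppose that there is a counterexample. Apply Lemma~\ref{lem:degeneration} to the Harder--Narasimhan filtration of the ambient bundle, whose slopes are non-positive. The resulting cycle is again a counterexample, and hence so is one of its components. So there is a counterexample $X$ which is a graded cone in an orthogonal sum $E=E_1\oplus\dots\oplus E_p$ of semistable bundles of degree zero. Keeping the rank of $E$ fixed, choose such a counterexample with $p$ maximal. By Lemma~\ref{lem:unstable}, the cone $X$ is semistable. Proposition~\ref{prop:semistable} then gives $\log Z(X)\geq\frac12\log(d/5)$.

Let $\delta=\deg X$, and let $\pi:Y\to\PP(X)$ be the normalization. The essential minimum of $\pi^*\ov{\cO(1)}$ is $\log Z(X)$. For $t<\frac12\log(d/5)$, let $s\in H^0(Y,\pi^*\cO(k))$ be a section as in Theorem~\ref{thm:ballay}. The cycle $\pi_*\cdiv s$ corresponds to an effective $(d-1)$-cycle $X'$ of degree $k\delta$ in $E$. By \eqref{eq:induction}, the projection formula and the induction hypothesis,
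\[
 k\height(X)\geq\height(X')+k\delta t\geq k\delta(\kappa_{d-1}+t).
\]
Letting $t$ tend to $\frac12\log(d/5)$, we get $\height(X)\geq \kappa_d\delta$. This is a contradiction.
\end{proof}

\section{Generic intersections}\label{sec:intersections}

Let $Y$ be a projective variety of dimension $N$ with morphisms $\varphi_j:Y\to\PP(E_j)$ for $j=1,\dots,m$, where $m\leq N$ and the $E_j$ are Hermitian bundles. Fix real numbers $c_j>\mumax(E_j)+\gamma/2$, and let $\ov L_j$ be $\varphi_j^*\ov{\cO(1)}$ with its Archimedean metrics multiplied by $e^{-c_j}$. Fix also semipositive adelic line bundles $\ov D_0,\dots,\ov D_{N-m}$ on $Y$, and abbreviate this list by $\ov{\mathbf D}$.

\begin{theorem}\label{thm:intersections}
For a Zariski dense set of $(\ell_1,\dots,\ell_m)\in\prod E_j^\vee$, the divisors $V_j=\cdiv(\varphi_j^*\ell_j)$ intersect properly and
\[
 \adeg(\ov{\mathbf D}\mid V_1\cdots V_m)\leq\adeg(\ov{\mathbf D},\ov L_1,\dots,\ov L_m\mid Y).
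\]
\end{theorem}

\begin{proof}
We choose the $\ell_j$ one after another. A subset of a product is dense if its fibres over a dense subset of the first factor are dense. So it suffices to prove the following. Given $j$ and an effective cycle $Y'$ of dimension $N-j+1$ on $Y$, there is a dense set of $\ell\in E_j^\vee$ such that $\varphi_j^*\ell$ vanishes on no component of $Y'$ and
\begin{equation}\label{eq:step}
 \adeg(\ov{\mathbf D},\ov L_{j+1},\dots,\ov L_m\mid Y'\cdot\cdiv\varphi_j^*\ell)\leq\adeg(\ov{\mathbf D},\ov L_j,\dots,\ov L_m\mid Y').
\end{equation}
The first condition holds on a dense open set. By \eqref{eq:induction}, the left hand side of \eqref{eq:step} minus the right hand side equals
\[
 A\Big(\sum_vn_v\int\log\frac{|\ell(x)|_v}{\|x\|_v}\,d\omega_v(x)-c_j\Big),
\]
where $A\geq0$ and the $\omega_v$ are probability measures on the analytifications of $\PP(E_j)$, all independent of $\ell$. If $A=0$ there is nothing to prove.

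At a finite place the integral is at most $\log\|\ell\|_v$. At an Archimedean place it is at most $\frac12\log q_v(\ell)$ by concavity of the logarithm, where for $\varepsilon>0$ we put
\[
 q_v(\ell)=\int\frac{|\ell(x)|_v^2}{\|x\|_v^2}\,d\omega_v(x)+\frac\varepsilon{\dim E_j}\|\ell\|_v^2.
\]
Thus \eqref{eq:step} holds whenever $\ell$ has height at most $e^{c_j}$ in $(E_j^\vee)^q$. Each $q_v$ is a positive definite Hermitian form of trace $1+\varepsilon$. Since $\mumin(E_j^\vee)=-\mumax(E_j)$, Proposition~\ref{prop:trace} gives
\[
 Z\big((E_j^\vee)^q\big)^2\leq(1+\varepsilon)\,e^{\gamma+2\mumax(E_j)}<e^{2c_j}
\]
for small $\varepsilon$. So these $\ell$ are Zariski dense.
\end{proof}

\begin{remark}
The threshold for $c_j$ is optimal up to an absolute additive constant. Take $m=1$ and $Y=\PP(E)$ with $E$ semistable of rank $n\geq2$, and let all the $\ov D_i$ be $\ov{\cO(1)}$. By \eqref{eq:linear}, the inequality of the theorem reads $\log H(\ell)-\frac12\eta_{n-1}\leq c_1$. By \eqref{eq:zhang} for $E^\vee$, it can hold on a Zariski dense set only if $c_1\geq\mumax(E)-\frac12$.
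\end{remark}

\end{document}
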